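\documentclass[12pt,reqno]{amsproc}
\usepackage{amsfonts,amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Ktop}{\mathfrak K_{top}^{(2)}}
\DeclareMathOperator{\wdef}{def}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\begin{document}

\centerline{\Large\bf An Infinite Kazhdan Group}
\vspace{0.3cm}
\centerline{\Large\bf Whose Reduced C$^*$-algebra Is an MF Algebra}
\vspace{1cm}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent\textbf{Abstract: } We construct an infinite, residually
finite group $\Gamma$ with Kazhdan's property (T), together with a
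sequence of finite dimensional irreducible unitary representations
that converges strongly to its regular representation. In
particular, $C_r^*(\Gamma)$ is an MF algebra in the sense of
Blackadar and Kirchberg. This algebra is simple and has a unique
tracial state, and $\Gamma$ can be taken to be a quotient of any
prescribed Golod--Shafarevich group with property (T). As an
application, every finite family of self-adjoint generators of
$C_r^*(\Gamma)$ has topological orbit dimension $0$ and topological
free entropy dimension $1$.

\vspace{0.2cm}\noindent{\bf Keywords:} MF algebra, strong
convergence, property (T), Golod--Shafarevich group, topological
free entropy dimension

\vspace{0.2cm}\noindent{\bf 2020 Mathematics Subject
Classification:} Primary 46L05, Secondary 46L54, 22D55, 20F50

\section{Introduction}

Voiculescu's topological free entropy dimension \cite{Voi} measures
the set of matrix tuples that imitate, in operator norm, a given
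tuple in a C$^*$-algebra. Hadwin, Li and Shen \cite{HLS} studied it
by means of a C$^*$-algebra invariant, the topological orbit
dimension $\Ktop$. They also pointed out that such matrix tuples
exist to every accuracy exactly when the algebra is MF in the sense
of Blackadar and Kirchberg \cite{BK}. The first question of the
theory is therefore which algebras are MF. It is of particular
interest for reduced group C$^*$-algebras, where it is also the basic
existence question in the theory of strong convergence (see the
surveys \cite{Mag}, \cite{vH}).

Haagerup and Thorbj{\o}rnsen \cite{HT} proved that free groups have
finite dimensional representations converging strongly to the
regular representation, so that $C_r^*(F_n)$ is MF. The same holds for
limit groups \cite{LM} and for right-angled Artin groups \cite{MT}.
The reduced C$^*$-algebra of a countable amenable group is MF by
\cite{TWW}. Various amalgamated free products, graph products and
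extensions have recently been added in \cite{GKMP} and \cite{GKM}.

As far as we know, none of the existing constructions yields an
infinite group with property (T). Such a group has only finitely many
classes of unitary representations in each finite dimension, and
property (T) has mainly been associated with counterexamples in this
subject. Magee and de la Salle \cite{MdlS} showed that no sequence of
finite dimensional representations of $SL_4(\mathbb Z)$ converges
strongly to the regular one. Kazhdan groups are also used in the
recent constructions of non-MF groups (see the appendix of \cite{FSS}
and its references) and in Ozawa's proof that the hyperfinite II$_1$
factor is not quasidiagonal \cite{Oz}. It is natural to ask whether
property (T) is in itself an obstruction, either to strong
convergence or to the MF property of the reduced C$^*$-algebra. Our
main result shows that it obstructs neither.

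\vspace{0.2cm}
\noindent{\bf Theorem 6.2: } {\em Suppose that $p$ is a prime and $G$
is a group with property (T) and positive weighted deficiency with
respect to $p$. Then $G$ has an infinite quotient $\Gamma$ such that
\begin{enumerate}
\item[(i)] $\Gamma$ is a residually finite, just-infinite $p$-group
with property (T);
\item[(ii)] there are finite dimensional irreducible unitary
representations $\sigma_k$ of $\Gamma$, each with finite image,
satisfying
$$\lim_{k\to\infty}\|\sigma_k(z)\|=\|\lambda_\Gamma(z)\|,
\qquad\forall\ z\in\C[\Gamma];$$
\item[(iii)] $C_r^*(\Gamma)$ is a simple MF algebra with a unique
tracial state.
\end{enumerate}}
\vspace{0.2cm}

Every Golod--Shafarevich group has positive weighted deficiency, and
Ershov \cite{Er1} discovered that such groups can have property (T).
An explicit example for each prime $p\ge 67$, taken from \cite{EJ1},
is recalled in Example 2.1. Thus we obtain the following.

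\vspace{0.2cm}
\noindent{\bf Corollary 6.1: } {\em There is an infinite group with
property (T) which is purely matricial field. In particular, its
reduced C$^*$-algebra is an MF algebra.}
\vspace{0.2cm}

The analytic part of the proof is a criterion for strong convergence
whose hypothesis is purely algebraic. It involves neither freeness
nor rapid decay, and it requires no knowledge of the reduced norm.

\vspace{0.2cm}
\noindent{\bf Theorem 3.1: } {\em Suppose that $\Gamma$ is a countably
infinite group and $N_1\ge N_2\ge\cdots$ are normal subgroups of
finite index with trivial intersection. Suppose that $E_k\le N_k$ is
normal and of finite index in $\Gamma$, that $N_k/E_k$ is abelian,
and that any $[\Gamma:N_k]^k$ elements of $E_k$ generate an amenable
group. If $\chi_k$ is a uniformly random character of $N_k/E_k$, then
almost surely $\Ind_{N_k}^\Gamma\chi_k$ converges strongly to
$\lambda_\Gamma$.}
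\vspace{0.2cm}

The reason is that the expected moments of the induced representation
agree, up to an order much larger than the logarithm of its
dimension, with those of a quasi-regular representation with amenable
stabilizer. The problem is then to meet the hypothesis in a Kazhdan
group. For this we find subgroups $N$ whose weighted deficiency is
much larger than the logarithm of their index. The weighted
deficiency of $E=N^p[N,N]$ then exceeds any given power of the index
of $N$, and this leaves room to make all subgroups of $E$ with the
required number of generators finite.

Much of the group theory is borrowed. Making all subgroups with few
generators finite is an idea of Golod. Weighted deficiency, the
weighted Schreier formula, the rescaling of weights, and the device
of forcing dense subgroups to have finite index come from the work of
Ershov and Jaikin-Zapirain \cite{Er2}, \cite{EJ2}. Lemma 4.3 is a
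relative of Jaikin-Zapirain's subgroup growth estimate in the
appendix of \cite{Er2}. We prove these facts in the quantitative form
that we need. Inducing a random character corresponds to taking a
random abelian lift of a graph, as in \cite{BL} and \cite{MOP}.

Once microstates are known to exist, the invariants of \cite{Voi} and
\cite{HLS} can be computed.

\vspace{0.2cm}
\noindent{\bf Theorem 7.1: } {\em Let $\Gamma$ be a group constructed
in Theorem 6.2. For every family $x_1,\ldots,x_n$ of self-adjoint
generators of $C_r^*(\Gamma)$,
$$\Ktop(x_1,\ldots,x_n)=0\qquad\text{and}\qquad
\delta_{top}(x_1,\ldots,x_n)=1.$$}

Our construction does not provide a finite presentation of $\Gamma$,
and we prove nothing about lattices in Lie groups.

\vspace{0.2cm}
The paper is arranged as follows. Section 2 collects definitions.
Section 3 proves the criterion for strong convergence. In section 4
we estimate the weighted deficiency of subgroups of finite index, and
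in section 5 we construct quotients that satisfy the criterion.
Section 6 treats simplicity and completes the proof of the main
theorem. The two dimensions are computed in section 7.

\section{Definitions and preliminaries}

\subsection{MF algebras and strong convergence}
A separable C$^*$-algebra is {\em MF} if it embeds into
$\prod_k\mathcal M_{n_k}(\C)/\bigoplus_k\mathcal M_{n_k}(\C)$ for some
positive integers $n_k$. For a countable group $\Gamma$, let
$\lambda=\lambda_\Gamma$ be the left regular representation and
$\tau$ the canonical faithful trace on $C_r^*(\Gamma)$.

\begin{definition}
A sequence of finite dimensional unitary representations $\pi_k$ of
$\Gamma$ {\em converges strongly} to $\lambda$ if
$\|\pi_k(z)\|\to\|\lambda(z)\|$ for every $z\in\C[\Gamma]$. If such a
sequence exists, $\Gamma$ is called {\em purely matricial field}
\cite{MdlS}.
\end{definition}

In this case $z\mapsto(\pi_k(z))_k$ induces an embedding as above, so
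$C_r^*(\Gamma)$ is MF.

We use the following standard facts from \cite{BHV}. Property (T)
implies finite generation, and it passes to quotients and to
subgroups of finite index. An amenable group with property (T) is
finite. If $H\le\Gamma$ is amenable, then the quasi-regular
representation on $\ell^2(\Gamma/H)$ satisfies
\begin{equation}
\|\lambda_{\Gamma/H}(z)\|\le\|\lambda(z)\|,\qquad\forall\ z\in\C[\Gamma].
\end{equation}

\subsection{Norm-microstates}
Let $x=(x_1,\ldots,x_n)$ be a family of self-adjoint generators of a
unital C$^*$-algebra $\mathcal A$. Fix $R>\max_i\|x_i\|$ and an
enumeration $P_1,P_2,\ldots$ of the noncommutative polynomials with
coefficients in $\mathbb Q+i\mathbb Q$. Let $\Omega(k,r)$ be the set
of $n$-tuples $A$ of self-adjoint $k\times k$ matrices of norm at
most $R$ such that $|\|P_j(A)\|-\|P_j(x)\||\le 1/r$ for all $j\le r$.

Let $\nu_\infty(\Omega,\omega)$ be the least number of operator norm
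balls of radius $\omega$, centered in $\Omega$, that cover $\Omega$.
Let $o_2(\Omega,\omega)$ be the least number of unitary orbits of
points of $\Omega$ whose $\omega$-neighborhoods cover $\Omega$, for
the norm $\|A\|_2=(\sum_i k^{-1}\Tr(A_i^*A_i))^{1/2}$. Then
$$
\begin{aligned}
\delta_{top}(x)&=\limsup_{\omega\to0^+}\ \inf_r\ \limsup_{k\to\infty}
\frac{\log\nu_\infty(\Omega(k,r),\omega)}{-k^2\log\omega},\\
\Ktop(x)&=\limsup_{\omega\to0^+}\ \inf_r\ \limsup_{k\to\infty}
\frac{\log o_2(\Omega(k,r),\omega)}{k^2}.
\end{aligned}
$$
The following known results are used only in section 7.

\begin{lemma}
{\rm (i)} {\rm \cite[Theorems 3.1 and 3.2]{HLS}} The number $\Ktop(x)$
depends only on $\mathcal A$, and $\delta_{top}(x)\le\max\{\Ktop(x),1\}$.

{\rm (ii)} {\rm \cite[Theorem 5.2]{HS}} If $\mathcal A$ is an infinite
dimensional simple MF algebra with a unique tracial state, then
$\delta_{top}(x)\ge1$.
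\end{lemma}

\subsection{The pro-$p$ topology}
Fix a prime $p$. We write $g^h=h^{-1}gh$ and $[g,h]=g^{-1}g^h$, and
longer commutators are left-normed. A {\em $p$-group} is a group in
which the order of every element is a power of $p$. For a finitely
generated group $G$, put $\Phi(G)=G^p[G,G]$ and let $\Phi^j(G)$ be the
$j$-th iterate. The quotient $G/\Phi^j(G)$ is a finite $p$-group with
Frattini subgroup $\Phi(G)/\Phi^j(G)$. Hence, for a subgroup $L\le G$,
\begin{equation}
L\,\Phi(G)=G\quad\Longrightarrow\quad L\,\Phi^j(G)=G,\qquad\forall\ j\ge1.
\end{equation}
The subgroups $\Phi^j(G)$ form a base at $1$ for the pro-$p$ topology,
which need not be Hausdorff. The words {\em open}, {\em dense} and
{\em closure}, applied to subsets of a group, refer to this topology.
A normal subgroup is open exactly when its index is a power of $p$.

A group is {\em just-infinite} if it is infinite and all of its
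nontrivial normal subgroups have finite index. By Zorn's lemma, every
infinite finitely generated group has a just-infinite quotient.

\subsection{Weighted presentations (see \cite{EJ2})}
Let $F=F(X)$ be the free group on a finite set $X$, and let
$w:X\to(0,1)$. Embed $F$ into the algebra of noncommutative power
series $\Fp\langle\!\langle u_x:x\in X\rangle\!\rangle$ by
$x\mapsto 1+u_x$. The {\em weight} of a monomial
$u_{x_1}\cdots u_{x_m}$ is $w(x_1)\cdots w(x_m)$. For each $t>0$, only
finitely many monomials have weight at least $t$. For a series $a$,
let $|a|$ be the largest weight of a monomial occurring in $a$, with
$|0|=0$. Then $|a+b|\le\max\{|a|,|b|\}$ and $|ab|\le|a||b|$. Define
$$W(g)=|g-1|,\qquad g\in F.$$
The identities $g^p-1=(g-1)^p$ and
$[g,h]-1=g^{-1}h^{-1}\big((g-1)(h-1)-(h-1)(g-1)\big)$, together with
$gh-1=(g-1)+g(h-1)$, give
\begin{equation}
\begin{gathered}
W(g^{-1})=W(g),\qquad W(gh)\le\max\{W(g),W(h)\},\\
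W([g,h])\le W(g)W(h),\qquad W(g^p)\le W(g)^p.
\end{gathered}
\end{equation}
In particular, $\{g:W(g)<t\}$ and $\{g:W(g)\le t\}$ are open normal
subgroups of $F$ for every $t>0$. If an endomorphism $\theta$ of $F$
satisfies $W(\theta(x))\le w(x)$ for all $x\in X$, then
$W\circ\theta\le W$, as one sees by substituting $\theta(x)-1$ for
$u_x$. For a countable family $S$ in $F$, write
$W(S)=\sum_{s\in S}W(s)$.

\begin{definition}
A {\em weighted presentation} $(X,R,w)$ of a group $G$ consists of $X$
and $w$ as above, a surjection $q:F(X)\to G$, and a countable family
$R$ whose normal closure is $\ker q$. Its {\em deficiency} is
$$W(X)-W(R)-1.$$
The {\em weighted deficiency} $\wdef(G)$ is the supremum of the
deficiencies of the weighted presentations of $G$.
\end{definition}

Golod--Shafarevich groups are those with a presentation of positive
deficiency in which $w$ is constant.

\begin{example}[{\cite[Section 7]{EJ1}}]
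For a prime $p\ge67$, let
$$G=\langle\, x_1,\ldots,x_9\ |\ x_i^p,\ [x_i,x_j,x_j]\ \ (i\ne j)\,\rangle.$$
With $w\equiv1/5$, the deficiency is at least
$\frac95-\frac{72}{125}-\frac{9}{5^p}-1>0$.

Theorem 1.2 of \cite{EJ1} implies that a group generated by $d$ finite
subgroups has property (T) if these are pairwise
$\epsilon$-orthogonal for some $\epsilon<1/(d-1)$. Here $H$ and $K$ are
$\epsilon$-orthogonal if, in every unitary representation of
$\langle H,K\rangle$ without nonzero invariant vectors, a unit vector
fixed by $H$ and a unit vector fixed by $K$ have inner product of
modulus at most $\epsilon$. The group $\langle x_i,x_j\rangle$ is a
quotient of the Heisenberg group of order $p^3$. Inspection of the
irreducible representations of the latter shows that
$\langle x_i\rangle$ and $\langle x_j\rangle$ are
$p^{-1/2}$-orthogonal. Since $p^{-1/2}<1/8$, the group $G$ has
property (T).
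\end{example}

\section{A criterion for strong convergence}

The criterion rests on the following moment estimate.

\begin{lemma}
Suppose that $E\le N$ are normal subgroups of finite index in a
countable group $\Gamma$, that $N/E$ is abelian, and that any $M$
elements of $E$ generate an amenable group. Let $n=[\Gamma:N]$, let
$\chi$ be a uniformly random character of $N/E$, and let
$\pi_\chi=\Ind_N^\Gamma\chi$. If $z\in\C[\Gamma]$ and $m\ge1$ satisfy
$|\supp z|^{2m}\le M$, then
$$\mathbb E\,\|\pi_\chi(z)\|^{2m}\le n\,\|\lambda(z)\|^{2m}.$$
\end{lemma}

\begin{proof}
The formula for an induced character gives
\begin{equation}
\Tr\pi_\chi(g)=
\begin{cases}\sum_{tN\in\Gamma/N}\chi(t^{-1}gt),& g\in N,\\ 0,& g\notin N.\end{cases}
\end{equation}
Since $E$ is normal in $\Gamma$, it follows that
$\mathbb E\,\Tr\pi_\chi(g)$ equals $n$ for $g\in E$ and $0$ otherwise.

Write $y=(z^*z)^m=\sum_g y_g\,g$. The support of $y$ has at most $M$
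elements, so the subgroup $H$ generated by $E\cap\supp y$ is amenable.
Since $H\le E$, we have $H\cap\supp y=E\cap\supp y$. Therefore
$$
\mathbb E\,\|\pi_\chi(z)\|^{2m}\le\mathbb E\,\Tr\pi_\chi(y)
=n\sum_{g\in E}y_g=n\sum_{g\in H}y_g
=n\,\langle\lambda_{\Gamma/H}(y)\delta_H,\delta_H\rangle.
$$
By (2.1), the right side is at most
$n\|\lambda(y)\|=n\|\lambda(z)\|^{2m}$.
\end{proof}

\begin{theorem}
Suppose that $\Gamma$ is a countably infinite group and
$N_1\ge N_2\ge\cdots$ are normal subgroups of finite index with
trivial intersection. Suppose that $E_k\le N_k$ is normal and of
finite index in $\Gamma$, that $N_k/E_k$ is abelian, and that any
$[\Gamma:N_k]^k$ elements of $E_k$ generate an amenable group. If
$\chi_k$ is a uniformly random character of $N_k/E_k$, then almost
surely $\pi_k=\Ind_{N_k}^\Gamma\chi_k$ converges strongly to
$\lambda$.
\end{theorem}

\begin{proof}
Put $n_k=[\Gamma:N_k]$, and note that $n_k\to\infty$. Fix
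$0\ne z\in\C[\Gamma]$ and $\epsilon>0$. Let
$$s=\max\{2,|\supp z|\},\qquad \beta=\frac{\log(1+\epsilon)}{\log s},
\qquad m_k=\Big\lfloor\frac{k\log n_k}{2\log s}\Big\rfloor .$$
For large $k$, Lemma 3.1 and Markov's inequality give
$$
\mathbb P\big(\|\pi_k(z)\|>(1+\epsilon)\|\lambda(z)\|\big)
\le n_k(1+\epsilon)^{-2m_k}\le(1+\epsilon)^2\,n_k^{1-k\beta}.
$$
These bounds are summable in $k$. By the Borel--Cantelli lemma, almost
surely
$$\limsup_{k\to\infty}\|\pi_k(z)\|\le\|\lambda(z)\|$$
for all $z$ with coefficients in $\mathbb Q+i\mathbb Q$. Every unitary
representation is contractive for the $\ell^1$-norm, so the inequality
then holds for all $z\in\C[\Gamma]$.

The reverse inequality holds for every choice of the characters. Fix
$m$. When $k$ is large, $N_k$ contains no nontrivial element of the
support of $(z^*z)^m$, so (3.1) gives
$$\|\pi_k(z)\|^{2m}\ge n_k^{-1}\Tr\pi_k((z^*z)^m)=\tau((z^*z)^m).$$
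Since $\tau$ is faithful, $\tau((z^*z)^m)^{1/2m}\to\|\lambda(z)\|$ as
$m\to\infty$. Hence $\liminf_k\|\pi_k(z)\|\ge\|\lambda(z)\|$.
\end{proof}

\section{Weighted deficiency in subgroups of finite index}

The aim of this section is to find open normal subgroups $N$ for which
$\wdef(\Phi(N))$ exceeds a prescribed power of the index of $N$.

\subsection{Subgroups of index $p$}
Fix a weighted presentation $(X,R,w)$ of a group $G$. We regard a
homomorphism $\varphi:G\to\Fp$ also as a homomorphism on $F=F(X)$. If
$\varphi\ne0$, its {\em level} is
\begin{equation}
\ell(\varphi)=\min\{w(x):x\in X,\ \varphi(x)\ne0\}
=\min\{W(g):g\in F,\ \varphi(g)\ne0\}.
\end{equation}
The two minima agree for every nonzero homomorphism $F\to\Fp$. Indeed,
if $\varphi(g)\ne0$, then some $x$ with $\varphi(x)\ne0$ has exponent
sum in $g$ not divisible by $p$, and so $u_x$ occurs in $g-1$.

The next lemma is the weighted Schreier formula of \cite{Er2},
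\cite{EJ2}.

\begin{lemma}
Suppose that $(X,R,w)$ has deficiency $D>0$ and that
$\varphi:G\to\Fp$ is a nonzero homomorphism. Then $\ker\varphi$ has a
weighted presentation $(X',R',w')$ of deficiency at least
$2^{\ell(\varphi)}D$, in which $X'$ is a free basis of
$F'=q^{-1}(\ker\varphi)$ and the function $W'$ is the restriction of
$W$ to $F'$.
\end{lemma}

\begin{proof}
Let $t=\ell(\varphi)$, and choose $x\in X$ with $\varphi(x)\ne0$ and
$w(x)=t$. For each $y\in X\setminus\{x\}$ with $\varphi(y)\ne0$, choose
an integer $a_y$ with $\varphi(yx^{a_y})=0$. Let $\theta$ be the
automorphism of $F$ that sends each such $y$ to $yx^{a_y}$ and fixes
the other generators. Since $w(y)\ge t$ for these $y$, neither
$\theta$ nor $\theta^{-1}$ increases the weight of a generator. Thus
$W\circ\theta=W$. Replacing $X$ by $\theta(X)$, we may assume that
$\varphi(y)=0$ for all $y\in X\setminus\{x\}$, without changing $W$.

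For $g\in F'$, put $g_0=g$ and $g_{j+1}=[g_j,x]$. By induction,
\begin{equation}
g_j\in\langle g,g^x,\ldots,g^{x^{j-1}}\rangle\, g^{x^j}.
\end{equation}
By Schreier's theorem, $F'$ is free on $x^p$ and the elements
$y^{x^j}$ with $y\ne x$ and $0\le j<p$. Moreover, $\ker q$ is the
normal closure in $F'$ of the elements $r^{x^j}$ with $r\in R$ and
$0\le j<p$. By (4.2) we may instead take
$$X'=\{x^p\}\cup\{y_j:y\in X\setminus\{x\},\ 0\le j<p\},\qquad
R'=\{r_j:r\in R,\ 0\le j<p\}.$$
Define $w'(x^p)=t^p$ and $w'(y_j)=w(y)t^j$.

We check that $W'=W$ on $F'$. Write $u=u_x$. Order the monomials first
by weight and then lexicographically, with $u$ as the largest letter.
Of two distinct monomials of equal weight, neither is a prefix of the
other, so this total order is compatible with multiplication. Every
nonzero series has a largest monomial, and largest monomials multiply.
We have $x^p-1=u^p$. By the commutator identity preceding (2.3), the
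part of top weight of $y_j-1$ is the $j$-fold ring commutator of $u_y$
with $u$, whose largest monomial is $u^ju_y$. None of the words
$$u^p,\qquad u^ju_y\quad(y\ne x,\ 0\le j<p)$$
is a prefix of another, so they generate a free monoid. Consequently
the substitution $u_{x'}\mapsto x'-1$ $(x'\in X')$ sends distinct
monomials to series with distinct largest monomials, and it preserves
their weights. It therefore preserves $|\cdot|$, which proves that
$W'=W$ on $F'$.

Finally, put $\sigma=1+t+\cdots+t^{p-1}$. Then
$$W(X')-1=\sigma(W(X)-t)+t^p-1=\sigma(W(X)-1),$$
while $W(R')\le\sigma W(R)$ by (2.3). The new deficiency is at least
$\sigma D$, and $\sigma\ge1+t\ge2^t$.
\end{proof}

The lemma can be iterated, and $W$ remains the same throughout. By
(4.1), restricting a homomorphism to one of the subgroups so obtained
does not lower its level, provided that the restriction is nonzero.
Since a finite $p$-group has a normal series with factors of order
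$p$, we also see that
\begin{equation}
\wdef(N)\ge\wdef(G)\quad\text{if $\wdef(G)>0$ and $N$ is open and normal in $G$.}
\end{equation}

\begin{lemma}
Suppose that $(X,R,w)$ has deficiency $D>0$. Let $V_t$ be the vector
space consisting of $0$ and the homomorphisms $G\to\Fp$ of level at
least $t$. Then
$$\int_0^1\dim V_t\,dt\ge D+1.$$
Consequently $\Phi(G)\ne G$ and $\wdef(\Phi(G))\ge2^{D+1}D$.
\end{lemma}

\begin{proof}
By (4.1), a homomorphism $F\to\Fp$ that vanishes on the generators of
weight less than $t$ vanishes on every $r$ with $W(r)<t$. Hence
$$\dim V_t\ge\#\{x\in X:w(x)\ge t\}-\#\{r\in R:W(r)\ge t\}.$$
The integral of the right side is $W(X)-W(R)=D+1$.

The spaces $V_t$ form a flag. Choose a basis
$\varphi_1,\ldots,\varphi_d$ of $\mathrm{Hom}(G,\Fp)$ that contains a
basis of each of them. Then $\sum_i\ell(\varphi_i)=\int_0^1\dim V_t\,dt$
and $\bigcap_i\ker\varphi_i=\Phi(G)$. The restriction of $\varphi_i$ to
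$\bigcap_{j<i}\ker\varphi_j$ is nonzero, and its level is at least
$\ell(\varphi_i)$. Applying Lemma 4.1 to these restrictions in turn
gives the result.
\end{proof}

\subsection{Deficiency compared with index}

\begin{lemma}
Suppose that $\wdef(G)>0$. For every $C>0$ there is an open normal
subgroup $N$ of $G$ with
$$\wdef(N)>C\,(1+\log_2[G:N]).$$
\end{lemma}

\begin{proof}
Fix a weighted presentation of deficiency $D>0$. For $t>0$, let
$G_{\le t}$ and $G_{<t}$ be the images in $G$ of $\{W\le t\}$ and
$\{W<t\}$. They form a descending sequence of open normal subgroups,
because the weights of monomials form a sequence decreasing to $0$. By
(2.3), $G_{\le t}/G_{<t}$ is an elementary abelian central subgroup of
$G/G_{<t}$. We can therefore refine this sequence to a chain of normal
subgroups
$$G=N_0>N_1>N_2>\cdots,\qquad [N_{i-1}:N_i]=p,$$
which a priori might be finite. For each $i$ there is a number $t_i$
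with
$$G_{<t_i}\le N_i<N_{i-1}\le G_{\le t_i},$$
and $t_1\ge t_2\ge\cdots$. A homomorphism $N_{i-1}\to\Fp$ with kernel
$N_i$ has level at least $t_i$. By Lemma 4.1, each $N_L$ has a weighted
presentation, with the same function $W$, of deficiency at least
\begin{equation}
2^{t_1+\cdots+t_L}D.
\end{equation}

A homomorphism $N_L\to\Fp$ of level at least $t$ vanishes on
$N_L\cap G_{<t}$. The index of this subgroup in $N_L$ is $p^{d(t)}$,
where $d(t)=\#\{i>L:t_i\ge t\}$. Lemma 4.2, applied to $N_L$, gives
$$\sum_{i>L}t_i=\int_0^1d(t)\,dt\ge1.$$
This holds for every $L$. Hence the chain is infinite and
$\sum_it_i=\infty$.

Now replace $w$ by $w^s$, where $s>1$. This replaces $W$ by $W^s$.
Since $X$ is finite and $W(r)^s\le W(r)$, the deficiency stays positive
when $s$ is close to $1$. The same chain serves for the new weights,
with $t_i^s$ in place of $t_i$. The preceding paragraph therefore
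shows that
\begin{equation}
\sum_i t_i^s=\infty\qquad\text{for some } s>1.
\end{equation}

If the lemma were false, (4.4) would give
$2^{Lt_L}D\le C(1+L\log_2p)$ for all $L\ge1$. Then $t_L=O(L^{-1}\log L)$,
which contradicts (4.5).
\end{proof}

\begin{theorem}
Suppose that $G$ is a finitely generated group and $U$ is an open
normal subgroup with $\wdef(U)>0$. For every positive integer $k$,
there is an open normal subgroup $N$ of $G$ such that $N\le U$,
$\Phi(N)\ne N$, and
$$\wdef(\Phi(N))>2\,[G:N]^k.$$
\end{theorem}

\begin{proof}
Let $a=[G:U]$. By Lemma 4.3, there is an open normal subgroup $N'$ of
$U$ with $\wdef(N')>ak(1+\log_2[U:N'])$. It has at most $a$ conjugates
in $G$, all normal in $U$ and of the same index. Their intersection
$N$ is open and normal in $G$, and $n=[G:N]\le a[U:N']^a$. Thus
$$\log_2n\le a\,(1+\log_2[U:N']).$$
By (4.3), $N$ has a weighted presentation of deficiency
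$D>\max\{1,k\log_2n\}$. Lemma 4.2 now gives $\Phi(N)\ne N$ and
$\wdef(\Phi(N))\ge2^{D+1}D>2n^k$.
\end{proof}

\section{Strong convergence in quotients of Golod--Shafarevich groups}

\subsection{Adding relations}

\begin{lemma}
Suppose that $G$ is a finitely generated group, $M$ is a positive
integer, and $E$ is an open normal subgroup of $G$ with
$\wdef(E)>2M$. Then there is a normal subgroup $K$ of $G$, contained in
$\Phi(E)$, such that $E'=E/K$ has the following properties:
\begin{enumerate}
\item[(i)] $\wdef(E')>0$;
\item[(ii)] any $M$ elements of $E'$ generate a finite $p$-group;
\item[(iii)] no proper subgroup of $E'$ maps onto $E'/\Phi(E')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a weighted presentation $(X,R,w_0)$ of $E$ of deficiency greater
than $2M$, with function $W_0$. Put $c=1/(2M)$ and $w=cw_0$. Every
nonconstant monomial has its weight multiplied by at most $c$, so
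$W\le cW_0\le c$, while $W(X)=cW_0(X)$. The deficiency $\delta$ of
$(X,R,w)$ therefore satisfies
$$\delta\ge c\,(W_0(X)-W_0(R))-1>0.$$

Let $T$ be a transversal for $E$ in $G$. For $e\in E$, define
$$v(e)=\max_{t\in T}\ \inf\{W(g):g\in F(X),\ q(g)=e^t\}.$$
Then $v\le c$, and $v$ satisfies the relations (2.3). In particular,
\begin{equation}
v(e)\le c^{2^j},\qquad\forall\ e\in\Phi^j(E).
\end{equation}
Suppose that $S$ is a countable family in $\Phi(E)$ with
\begin{equation}
v(S)=\sum_{s\in S}v(s)<\frac{\delta}{|T|},
\end{equation}
and let $K$ be its normal closure in $G$. Then $K\le\Phi(E)$, and $K$
is the normal closure in $E$ of the elements $s^t$ with $s\in S$ and
$t\in T$. These elements have lifts to $F(X)$ of total weight less than
$\delta$. Adding the lifts to $R$ shows that (i) holds. It remains to
choose $S$.

(a) Let $h_1,\ldots,h_M\in E$. For $j\ge2$, consider the family
consisting of the commutators $[h_{i_1},\ldots,h_{i_j}]$ and the powers
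$h_i^{p^j}$. It lies in $\Phi(E)$, and the sum of $v$ over it is at most
$$(Mc)^j+Mc^{p^j}=2^{-j}+Mc^{p^j},$$
which tends to $0$ as $j\to\infty$. In any quotient where this family
is trivial, the $h_i$ have $p$-power order and generate a nilpotent
group. Hence they generate a finite $p$-group.

(b) Let $Y$ be a finite subset of $E$ with $\langle Y\rangle\Phi(E)=E$.
Given $j\ge1$, use (2.2) to choose, for each $x\in X$, an element
$y_x\in\langle Y\rangle$ with $y_x^{-1}q(x)\in\Phi^j(E)$. By (5.1), the
sum of $v$ over the family $\{y_x^{-1}q(x)\}_{x\in X}$ is at most
$|X|c^{2^j}$, which tends to $0$. In any quotient of $E$ where this
family is trivial, the image of $Y$ is a generating set.

There are countably many tuples in (a) and countably many sets in (b).
For each of them choose $j$ so large that the union $S$ of all the
resulting families satisfies (5.2). Then (ii) follows from (a). If
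$L\le E'$ maps onto the finite group $E'/\Phi(E')=E/\Phi(E)$, then $L$
contains the image of a set $Y$ as in (b), and so $L=E'$. This proves
(iii).
\end{proof}

\subsection{Golod chains}

\begin{definition}
A {\em Golod chain} in a finitely generated group $\Gamma$ is a
sequence of open normal subgroups $N_k$ such that, with
$E_k=\Phi(N_k)$, the following hold for all $k\ge1$:
\begin{enumerate}
\item[(G1)] $N_{k+1}\le E_k$;
\item[(G2)] any $[\Gamma:N_k]^k$ elements of $E_k$ generate a finite
$p$-group;
\item[(G3)] no proper subgroup of $E_k$ maps onto $E_k/\Phi(E_k)$.
\end{enumerate}
\end{definition}

Each of these conditions passes to the images of the subgroups in any
quotient of $\Gamma$. Indeed, $\Phi$ commutes with surjections. For
(G2), the index does not increase and tuples can be lifted. For (G3),
take the preimage in $E_k$ of the subgroup in question.

\begin{lemma}
Every group $G$ with $\wdef(G)>0$ has an infinite quotient with a Golod
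chain.
\end{lemma}

\begin{proof}
We construct successive quotients $G_k$ of $G$, with open normal
subgroups $U_k$ satisfying $\wdef(U_k)>0$. Start with $G_0=U_0=G$.
Given $G_{k-1}$ and $U_{k-1}$, choose $N^{(k)}\le U_{k-1}$ by Theorem
4.1, with exponent $k$. Apply Lemma 5.1 to
$$E=\Phi(N^{(k)}),\qquad M=[G_{k-1}:N^{(k)}]^k,$$
and put $G_k=G_{k-1}/K$ and $U_k=E/K$. The image of $N^{(k)}$ in $G_k$
satisfies (G2) and (G3). Since $K\le E$ and $E\ne N^{(k)}$, we have
$[G_k:U_k]>[G_{k-1}:U_{k-1}]$.

Let $G_\infty$ be the direct limit of $G_0\to G_1\to\cdots$. The images
of the groups $N^{(k)}$ form a Golod chain in $G_\infty$. All kernels
introduced after step $k$ lie in the image of $U_k$, so $G_\infty$ maps
onto $G_k/U_k$ for every $k$. Hence $G_\infty$ is infinite.
\end{proof}

\begin{lemma}
Suppose that $\Gamma$ has a Golod chain $(N_k)$. Then:
\begin{enumerate}
\item[(i)] $\Gamma$ is a $p$-group, and every subgroup of finite index
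is open;
\item[(ii)] every subgroup of $\Gamma$ whose closure is open is itself
open;
\item[(iii)] if $\Gamma$ is just-infinite, then $\bigcap_kN_k=\{1\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Both $E_1$ and $\Gamma/E_1$ are $p$-groups. Hence so are $\Gamma$
and all of its finite quotients.

(ii) By (G1) and induction, $E_k\le\Phi^k(\Gamma)$. Thus the $E_k$, and
also the $N_k$, form a base of neighborhoods of $1$. If the closure of
$L$ is open, it contains some $E_k$. Since $E_k$ is open, $L\cap E_k$
is dense in $E_k$. Since $\Phi(E_k)$ is open, $L\cap E_k$ maps onto
$E_k/\Phi(E_k)$. By (G3), $L$ contains $E_k$.

(iii) The normal subgroup $\bigcap_kN_k$ is the closure of $\{1\}$. If
it were nontrivial, it would have finite index and so would be open.
By (ii), $\{1\}$ would be open, which is impossible in an infinite
group.
\end{proof}

\subsection{Main result of this section}

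\begin{theorem}
Every group $G$ with $\wdef(G)>0$ has a just-infinite quotient $\Gamma$
with a Golod chain $(N_k)$. Such a group $\Gamma$ is a residually finite
$p$-group. If $\chi_k$ is a uniformly random character of
$N_k/\Phi(N_k)$, then almost surely $\Ind_{N_k}^\Gamma\chi_k$ converges
strongly to $\lambda_\Gamma$.
\end{theorem}

\begin{proof}
Let $\Gamma$ be a just-infinite quotient of the group given by Lemma
5.2. It inherits a Golod chain. By Lemma 5.3, it is a $p$-group and
$\bigcap_kN_k=\{1\}$. By (G2), the hypotheses of Theorem 3.1 hold with
$E_k=\Phi(N_k)$.
\end{proof}

\section{Reduced C$^*$-algebras of Kazhdan groups}

\subsection{Simplicity}
A subgroup $H$ of a group $\Gamma$ is {\em residually normal} if there
is a finite set $S\subset\Gamma\setminus\{1\}$ that meets every
conjugate of $H$. Kennedy \cite{Ken} proved that $C_r^*(\Gamma)$ is
simple if and only if $\Gamma$ has no amenable residually normal
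subgroup. Breuillard, Kalantar, Kennedy and Ozawa \cite{BKKO} proved
that if $C_r^*(\Gamma)$ is simple, then it has a unique tracial state.
The use of minimal intersections below is a standard device from
Wilson's theory of just-infinite groups \cite{Wil}.

\begin{theorem}
Suppose that $\Gamma$ is a just-infinite group with property (T) and a
Golod chain. Then $C_r^*(\Gamma)$ is simple and has a unique tracial
state.
\end{theorem}

\begin{proof}
First, no nontrivial element of $\Gamma$ has a centralizer of finite
index. Indeed, the elements whose centralizers have finite index form a
normal subgroup $Z$. If $Z\ne\{1\}$, then $Z$ has finite index and is
finitely generated, so its center has finite index. This is impossible,
because $\Gamma$ is not amenable.

Suppose that $H$ is an amenable subgroup and that the finite set
$S\subset\Gamma\setminus\{1\}$ meets every conjugate of $H$. Then
$\Gamma$ is the union of the sets $\{g:s^g\in H\}$, $s\in S$. A finite
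union of nowhere dense sets is nowhere dense. So, for some $s\in S$, the
closure of the corresponding set contains a coset $g_0U$ of an open
normal subgroup $U$. Put $f=s^{g_0}$. By continuity, the closure
$\overline H$ contains $f^u$ for every $u\in U$. Hence it contains
$$L=\langle\,[f,u]:u\in U\,\rangle.$$
We have $L\le U$, and the identity $[f,uv]=[f,v][f,u]^v$ shows that $L$
is normal in $U$. By the first paragraph, $L\ne\{1\}$.

The group $L$ has finitely many conjugates in $\Gamma$, all normal in
$U$. Let $A$ be minimal among the nontrivial intersections of
conjugates of $L$. After conjugating $A$, we may assume that $A\le L$.
Let $A=A_1,A_2,\ldots,A_r$ be its distinct conjugates. They are normal
in $U$, and by minimality any two of them intersect trivially. Hence
they commute with one another. Put $B=A_2\cdots A_r$, with $B=\{1\}$ if
$r=1$. Then $B$ is normal in $U$. The product $AB$ is a nontrivial
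normal subgroup of $\Gamma$, so it is open.

Since $U$ is open, the closure of $H\cap U$ is $\overline H\cap U$,
which contains $A$. Thus the closure of the subgroup $(H\cap U)B$
contains $AB$. By Lemma 5.3(ii), $(H\cap U)B$ has finite index in $U$.
It follows that $U/B$ is amenable. It also has property (T), so it is
finite. Therefore $B$ is a subgroup of finite index that centralizes
$A\ne\{1\}$, contrary to the first paragraph.

Hence $\Gamma$ has no amenable residually normal subgroup, and the two
theorems quoted above apply.
\end{proof}

\subsection{The main theorem}

\begin{theorem}
Suppose that $p$ is a prime and $G$ is a group with property (T) and
positive weighted deficiency with respect to $p$. Then $G$ has an
infinite quotient $\Gamma$ such that
\begin{enumerate}
\item[(i)] $\Gamma$ is a residually finite, just-infinite $p$-group with
property (T);
\item[(ii)] there are finite dimensional irreducible unitary
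representations $\sigma_k$ of $\Gamma$, each with finite image, that
converge strongly to $\lambda_\Gamma$;
\item[(iii)] $C_r^*(\Gamma)$ is a simple MF algebra with a unique
tracial state.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $\Gamma$ as in Theorem 5.1. It inherits property (T) from $G$, so
(i) holds. Choose the characters so that
$\pi_k=\Ind_{N_k}^\Gamma\chi_k$ converges strongly. Then $C_r^*(\Gamma)$
is MF, and Theorem 6.1 gives the rest of (iii).

Let $\sigma_k$ be any irreducible subrepresentation of $\pi_k$. It
factors through the finite group $\Gamma/E_k$. For a free ultrafilter
$\gamma$, the function $z\mapsto\lim_{k\to\gamma}\|\sigma_k(z)\|$ is a
nonzero C$^*$-seminorm on $\C[\Gamma]$, dominated by the reduced norm.
Since $C_r^*(\Gamma)$ is simple, it equals the reduced norm. As $\gamma$
is arbitrary, (ii) follows.
\end{proof}

Applying the theorem to the group of Example 2.1 gives the next result.

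\begin{corollary}
There is an infinite group with property (T) which is purely matricial
field. In particular, its reduced C$^*$-algebra is an MF algebra.
\end{corollary}

The result can also be read as a statement about finite graphs.

\begin{corollary}
Let $\Gamma$ be a group constructed in Theorem 6.2, and fix a finite
symmetric generating set. For large $k$, the Cayley graph of
$\Gamma/N_k$ has a connected $p$-fold cover by a Schreier graph of
$\Gamma$, such that the sets of new adjacency eigenvalues converge, in
the Hausdorff metric, to the spectrum of the Cayley graph of $\Gamma$.
\end{corollary}

\begin{proof}
For $1\le j<p$, the character $\chi_k^j$ of the elementary abelian group
$N_k/E_k$ is again uniformly distributed. Hence almost surely
$\rho_k=\bigoplus_{j=1}^{p-1}\Ind_{N_k}^\Gamma\chi_k^j$ converges
strongly. Since $\Gamma$ is not amenable, $\rho_k$ has no nonzero
invariant vector for large $k$, and so $\chi_k\ne1$. Then
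$\Gamma/\ker\chi_k\to\Gamma/N_k$ is a $p$-fold cover, and $\rho_k$ is the
representation on $\ell^2(\Gamma/\ker\chi_k)\ominus\ell^2(\Gamma/N_k)$.
By functional calculus, strong convergence implies Hausdorff convergence
of the spectra of each self-adjoint element.
\end{proof}

\section{Topological free entropy dimension}

In general, free entropy dimensions depend on the generators (see
\cite{Shl}). Upper bounds in the presence of property (T) are known from
\cite{JS}, \cite{HJK} and \cite{Mac}, but they do not show that any
norm-microstates exist for the reduced algebra. Theorem 6.2 supplies
them, and the finite subgroups of $\Gamma$ give the exact value of the
orbit dimension.

\begin{lemma}
Suppose that $\Gamma$ is a just-infinite group with a Golod chain, and
let $s_1,\ldots,s_d\in\Gamma$. There are finite subgroups $K$ of
arbitrarily large order such that each $K_i=\langle K,s_i\rangle$ is
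finite.
\end{lemma}

\begin{proof}
Let $e$ be the largest of the orders of the $s_i$. Given $m$, choose $k$
with $[\Gamma:N_k]^k\ge me$. Since $E_k$ is infinite, (G2) allows us to
choose $h_1,\ldots,h_m\in E_k$ with
$h_j\notin\langle h_1,\ldots,h_{j-1}\rangle$ for each $j$. They generate
a finite group $K$ of order at least $2^m$. For fixed $i$, the
conjugates of the $h_j$ by the powers of $s_i$ are at most $me$ elements
of $E_k$. They generate a finite group normalized by $s_i$, so $K_i$ is
finite.
\end{proof}

\begin{theorem}
Let $\Gamma$ be a group constructed in Theorem 6.2. For every family
$x_1,\ldots,x_n$ of self-adjoint generators of $C_r^*(\Gamma)$,
$$\Ktop(x_1,\ldots,x_n)=0\qquad\text{and}\qquad
\delta_{top}(x_1,\ldots,x_n)=1.$$
\end{theorem}

\begin{proof}
Let $s_1,\ldots,s_d$ generate $\Gamma$, and let $x$ be the family of real
and imaginary parts of the $\lambda(s_i)$. By Lemma 2.1 and Theorem 6.2,
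it suffices to prove that $\Ktop(x)=0$. By Theorem 6.2, for each $r$ the
set $\Omega(k,r)$ is nonempty for infinitely many $k$. Thus
$\Ktop(x)\ge0$.

Fix $0<\omega<1$, and take $K$ and $K_i$ as in Lemma 7.1. Call a tuple of
representations $\rho_i:K_i\to\mathcal U(k)$ {\em admissible} if they
have a common restriction $\rho$ to $K$ and
$\dim_{\C}\rho(K)'\le2k^2/|K|$. We claim that, for large $r$ and all $k$,
each element of $\Omega(k,r)$ is within $\omega/4$, in $\|\cdot\|_2$, of
the tuple of real and imaginary parts of the $\rho_i(s_i)$ for some
admissible $(\rho_i)$.

Otherwise, choose a counterexample in $\Omega(k_r,r)$ for each $r$. These
define a unital embedding of $C_r^*(\Gamma)$ into a C$^*$-algebra
ultraproduct of the algebras $\mathcal M_{k_r}(\C)$. Finite dimensional
C$^*$-algebras are semiprojective, so the resulting representation of
each $K_i$ lifts to a sequence of representations. Two lifts of the same
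representation of $K$ are conjugate by unitaries tending to $1$ along the
ultrafilter. We may thus assume that the lifts have a common restriction
$\rho$ to $K$. By uniqueness of the trace, $k_r^{-1}\Tr\rho(g)\to0$ for
$1\ne g\in K$, and hence
$$\frac{\dim_{\C}\rho(K)'}{k_r^2}
=\frac1{|K|}\sum_{g\in K}\Big|\frac{\Tr\rho(g)}{k_r}\Big|^2
\longrightarrow\frac1{|K|}$$
along the ultrafilter. This contradiction proves the claim.

Put $b=\sum_i|K_i|$. There are at most $(k+1)^b$ possibilities for the
list of equivalence classes of the $\rho_i$. For each list that occurs,
fix one admissible tuple $(\rho_i^0)$, with common restriction $\rho^0$.
Every admissible tuple with the same list is simultaneously conjugate to
$(V_i\rho_i^0V_i^*)_i$ for some unitaries $V_i\in\rho^0(K)'$. Let
$\eta=\omega/(16d)$. By comparison of volumes, the unitary group of
$\rho^0(K)'$ has an $\eta$-net, in operator norm, with at most
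$(3/\eta)^{4k^2/|K|}$ points. Replacing each $V_i$ by a nearby point of
the net moves the associated self-adjoint tuple by at most
$2\eta\sqrt d<\omega/4$.

Thus $\Omega(k,r)$ is covered by the $\omega/2$-neighborhoods of at most
$(k+1)^b(3/\eta)^{4dk^2/|K|}$ unitary orbits. Moving the centers into
$\Omega(k,r)$ at most doubles the radius. Consequently
$$\inf_r\ \limsup_{k\to\infty}\frac{\log o_2(\Omega(k,r),\omega)}{k^2}
\le\frac{4d}{|K|}\log\frac3\eta .$$
Since $|K|$ can be arbitrarily large while $\omega$ stays fixed, we get
$\Ktop(x)\le0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BHV} B. Bekka, P. de la Harpe, A. Valette, {\em Kazhdan's
property (T)}, Cambridge University Press, 2008.

\bibitem{BL} Y. Bilu, N. Linial, Lifts, discrepancy and nearly optimal
spectral gap, Combinatorica 26 (2006), 495--519.

\bibitem{BK} B. Blackadar, E. Kirchberg, Generalized inductive limits of
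finite-dimensional C$^*$-algebras, Math. Ann. 307 (1997), 343--380.

\bibitem{BKKO} E. Breuillard, M. Kalantar, M. Kennedy, N. Ozawa,
C$^*$-simplicity and the unique trace property for discrete groups, Publ.
Math. IH\'ES 126 (2017), 35--71.

\bibitem{Er1} M. Ershov, Golod--Shafarevich groups with property (T) and
Kac--Moody groups, Duke Math. J. 145 (2008), 309--339.

\bibitem{Er2} M. Ershov, Kazhdan quotients of Golod--Shafarevich groups,
with appendices by A. Jaikin-Zapirain, Proc. London Math. Soc. 102 (2011),
599--636.

\bibitem{EJ1} M. Ershov, A. Jaikin-Zapirain, Property (T) for
noncommutative universal lattices, Invent. Math. 179 (2010), 303--347.

\bibitem{EJ2} M. Ershov, A. Jaikin-Zapirain, Groups of positive weighted
deficiency and their applications, J. Reine Angew. Math. 677 (2013),
71--134.

\bibitem{FSS} F. Fournier-Facio, R. Sauer, E. Schesler, Higher
Brin--Thompson groups are Kazhdan, arXiv:2610.09524.

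\bibitem{GKMP} D. Gao, S. Kunnawalkam Elayavalli, A. Manzoor, G. Patchell,
A new source of purely finite matricial fields, arXiv:2603.24502.

\bibitem{GKM} D. Gao, S. Kunnawalkam Elayavalli, M. Mj, Strongly converging
unitary representations for extensions by exact groups, arXiv:2607.29571.

\bibitem{HT} U. Haagerup, S. Thorbj{\o}rnsen, A new application of random
matrices: $Ext(C^*_{red}(F_2))$ is not a group, Ann. of Math. 162 (2005),
711--775.

\bibitem{HLS} D. Hadwin, Q. Li, J. Shen, Topological free entropy
dimensions in nuclear C$^*$-algebras and in full free products of unital
C$^*$-algebras, Canad. J. Math. 63 (2011), 551--590. Theorem numbers refer
to the arXiv version.

\bibitem{HS} D. Hadwin, J. Shen, Topological free entropy dimension in
unital C$^*$-algebras, J. Funct. Anal. 256 (2009), 2027--2068. Theorem
numbers are as cited in \cite{HLS}.

\bibitem{vH} R. van Handel, Strong convergence: a short survey,
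arXiv:2510.12520.

\bibitem{HJK} B. Hayes, D. Jekel, S. Kunnawalkam Elayavalli, Property (T)
and strong 1-boundedness for von Neumann algebras, arXiv:2107.03278.

\bibitem{JS} K. Jung, D. Shlyakhtenko, Any generating set of an arbitrary
property T von Neumann algebra has free entropy dimension $\le1$, J.
Noncommut. Geom. 1 (2007), 271--279.

\bibitem{Ken} M. Kennedy, An intrinsic characterization of
C$^*$-simplicity, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020), 1105--1119.

\bibitem{LM} L. Louder, M. Magee, Strongly convergent unitary
representations of limit groups, with an appendix by W. Hide and M. Magee,
arXiv:2210.08953.

\bibitem{Mac} C. MacMahon, 1-bounded entropy for C$^*$-algebras,
arXiv:2608.15409.

\bibitem{Mag} M. Magee, Strong convergence of unitary and permutation
representations of discrete groups, arXiv:2503.21619.

\bibitem{MdlS} M. Magee, M. de la Salle, $SL_4(\mathbb Z)$ is not purely
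matricial field, C. R. Math. Acad. Sci. Paris 362 (2024), 903--910.

\bibitem{MT} M. Magee, J. Thomas, Strongly convergent unitary
representations of right-angled Artin groups, arXiv:2308.00863.

\bibitem{MOP} S. Mohanty, R. O'Donnell, P. Paredes, Explicit near-Ramanujan
graphs of every degree, Proceedings of STOC 2020, 510--523.

\bibitem{Oz} N. Ozawa, The hyperfinite II$_1$ factor is not quasidiagonal,
arXiv:2609.08892.

\bibitem{Shl} D. Shlyakhtenko, On the isomorphism of semicircular algebras:
free complementation in free group factors, arXiv:2610.19590.

\bibitem{TWW} A. Tikuisis, S. White, W. Winter, Quasidiagonality of nuclear
C$^*$-algebras, Ann. of Math. 185 (2017), 229--284.

\bibitem{Voi} D. Voiculescu, The topological version of free entropy, Lett.
Math. Phys. 62 (2002), 71--82.

\bibitem{Wil} J. S. Wilson, Groups with every proper quotient finite, Proc.
Cambridge Philos. Soc. 69 (1971), 373--391.

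\end{thebibliography}

\end{document}
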